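\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2.7cm,right=2.7cm,top=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\par\medskip\noindent\underline{#1:}}

\begin{document}
\begin{center}
\textbf{\textsf{Periodic and connecting field lines of Beltrami flows with zeros\\ on compact $3$-manifolds}}
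\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent\textbf{Abstract:} By Taubes' proof of the Weinstein conjecture, a nowhere vanishing curl eigenfield with non-zero eigenvalue on a closed $3$-manifold has a periodic field line. We study what remains of this theorem when zeros are allowed. We show that it fails on every closed oriented $3$-manifold, and on every compact one with spherical boundary components: each carries a real analytic metric and a curl eigenfield with non-degenerate zeros and no periodic field line.

We then prove a Weinstein theorem which allows zeros. On a closed $3$-manifold with a real analytic metric, or a generic smooth one, every curl eigenfield with non-zero eigenvalue has a periodic field line or a field line that runs from a zero to a zero. More precisely, it has a periodic field line, a closed chain of connecting field lines, or infinitely many connecting field lines of unbounded length. In the analytic case the zeros may be degenerate and need not be isolated.}

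\section{Introduction}
A smooth vector field $X$ on an oriented Riemannian $3$-manifold $(M,g)$ is a \textbf{rotational Beltrami field} if
\begin{equation}
\curl X=\lambda X,\qquad \dv X=0
\end{equation}
for a smooth function $\lambda$ without zeros. The main examples are the eigenfields of the curl operator with non-zero eigenvalue. Such fields describe force-free magnetic equilibria, and they solve the stationary Euler equations with pressure $-|X|^2/2$. Arnold's structure theorem does not apply to them \cite{AK}, and their field lines can be chaotic or arbitrarily knotted \cite{Do,EP1}.

Gerner \cite{Ge} asked which features of the field lines are shared by all Beltrami fields. He proved that almost every field line is recurrent and that the interior zero set is countably $1$-rectifiable. For compact manifolds with $H^1_{dR}=0$ and fields tangent to the boundary, he also showed that the non-constant boundary field lines approach the zero set in both time directions. As a typical instance of his question he named the existence of periodic orbits.

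The general answers to this last problem assume that $X$ has no zeros. Etnyre and Ghrist \cite{EG} observed that $X$ is then a reparametrised Reeb field. On a closed manifold it therefore has a periodic orbit, by Hofer \cite{Ho} in many cases and by Taubes \cite{T1} in general; see \cite{HT,Re} for other non-vanishing steady flows. Taubes \cite[Theorem 2]{T3} also treats $1$-forms with $\alpha\wedge d\alpha\geq0$ and finds a periodic orbit or an invariant measure on $\{\alpha\wedge d\alpha=0\}$. For a field with a zero, the second alternative holds trivially.

Zeros, however, are common. They occur for an open set of parameters of the ABC flows \cite{Do}, and a non-degenerate zero survives every small perturbation. Recently Cardona and Kepplinger \cite{CK} developed the contact topology of curl eigenfields with non-degenerate zeros, and proposed to extract dynamical information about them by symplectic methods. The basic question is the following.

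\medskip\noindent\textit{Must a rotational Beltrami field on a closed $3$-manifold have a periodic field line even if it has zeros? If not, what takes its place?}

\medskip\noindent\textit{First}, we show that the answer to the first question is negative on every closed oriented $3$-manifold, even for real analytic data and non-degenerate zeros. The tool is an explicit surgery which changes the manifold, cuts prescribed orbits and creates no new periodic ones.

\medskip\noindent\textit{Second}, we show that field lines connecting zeros take the place of periodic orbits. This holds for all real analytic fields, and for smooth fields under a mild condition on the zeros. In particular it applies to all curl eigenfields with non-zero eigenvalue on flat tori, round spheres and closed hyperbolic manifolds.

\medskip The second result uses the Seiberg--Witten equations. The strategy of following a min-max value as the perturbation grows, and of controlling it by spectral flow, is due to Taubes \cite{T1,T2}. For harmonic $1$-forms, Hutchings and Lee \cite{HL} described how solutions should concentrate on closed orbits and on flow lines between zeros; analysis for harmonic forms with non-degenerate zeros is carried out in \cite{T4,Le}. The pointwise estimates of \cite{T1} need $|X|$ to be bounded below. We replace them by the inequality (\ref{defect}), which holds across an arbitrary zero set, and we use Valette's Lipschitz conic structure theorem \cite{Va} to keep the energy from disappearing into the zeros. The solutions are constructed without Floer homology. For this we use Manolescu's finite dimensional approximation \cite{Ma}, the idea of unfolding the Picard torus from \cite{KLS}, and a form of Struwe's monotonicity trick \cite{St}.

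\section{Main results}
\textbf{Conventions:} Manifolds are connected and oriented, and all data are smooth unless stated otherwise. We identify vector fields and $1$-forms by the metric, and $\Delta=-\dv\nabla$. The zero set of $X$ is denoted by $Z$. Periodic field lines are non-constant by definition. A \emph{connection} is a non-constant field line of finite length which converges to a zero as $t\to-\infty$ and to a zero as $t\to+\infty$. A \emph{closed chain} is a cyclic sequence of one or more connections such that each ends in the component of $Z$ in which the next one starts. If the zeros are isolated, a closed chain is a homoclinic orbit or a heteroclinic cycle.

\begin{defn}
The zeros of $X$ are of \emph{analytic type} if every zero has a smooth chart in which $C^{-1}|f|\leq|X|\leq C|f|$ for a constant $C$ and a real analytic vector valued map $f$.
\end{defn}

This holds if $X$ is real analytic near $Z$. It also holds at every non-degenerate zero and, taking a Taylor polynomial for $f$, at every zero $z$ near which $|X|\geq c\operatorname{dist}(\cdot,z)^N$ for some $c,N>0$.

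\begin{thm}[Weinstein theorem with zeros]\label{main}
Let $(M,g)$ be a closed $3$-manifold and let $X\not\equiv0$ be a rotational Beltrami field whose zeros are of analytic type. Then at least one of the following holds.
\begin{itemize}
\item $X$ has a periodic field line.
\item $X$ has a closed chain of connections.
\item $X$ has infinitely many connections, and their lengths are unbounded.
\end{itemize}
\end{thm}

Curl eigenfields with non-zero eigenvalue are analytic if the metric is, by elliptic regularity. For a generic metric all of them have non-degenerate zeros \cite[Theorem 1.1]{EP2}. Hence we obtain

\begin{cor}
Let $M$ be a closed $3$-manifold with a metric that is either real analytic or generic. Then every curl eigenfield with non-zero eigenvalue has a periodic field line or a connection.
\end{cor}

The connections cannot be omitted, on any manifold:

\begin{thm}[Aperiodic Beltrami fields]\label{example}
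Let $M$ be a compact $3$-manifold whose boundary is empty or a union of spheres. Then $M$ carries a real analytic metric and a vector field $X$, tangent to the boundary, such that $\curl X=X$, all zeros of $X$ are non-degenerate, and $X$ has no periodic field line.
\end{thm}

By \cite[Corollary 2.5]{Ge} this includes all compact manifolds with $H^1_{dR}(M)=0$, for example the ball. Theorem \ref{main} fails for $\lambda=0$, as irrational linear flows on $T^3$ show. It also fails for general boundaries, as the Reeb field of $dx+z(dy+\sqrt2\,dx)$ on $T^2\times[0,1]$ shows. We do not know whether the condition on the zeros can be dropped for smooth metrics, nor whether the third alternative is needed.

Theorem \ref{main} rests on three results, for which we keep its hypotheses. After reversing the orientation if necessary and replacing $(g,X)$ by $(\lambda^2g,\lambda^{-2}X)$, we may assume
\[
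\curl X=X .
\]
Unless stated otherwise, $C$ denotes a constant depending only on $(M,g,X)$.

\begin{lem}\label{potential}
The set $Z$ has finitely many components. There are $\theta\in(0,1)$, a Lipschitz function $F$ on $M$ and an open neighbourhood $U$ of $Z$ such that $\vol\{|X|<\delta\}\leq C\delta^\theta$ for all $\delta>0$, and
\[
|X-\nabla F|\leq\tfrac12|X|,\qquad |F|\leq C|X|^{1+\theta}\qquad\text{almost everywhere on }U.
\]
\end{lem}

Fix a spin structure. We let tangent vectors act on spinors by Hermitian endomorphisms with $\sigma(v)\sigma(v')=\ip{v}{v'}+i\sigma(v\times v')$. Hermitian products are linear in the first entry. A spinor $\Psi$ defines a vector field $q(\Psi)$ by $\ip{q(\Psi)}{v}=\ip{\sigma(v)\Psi}{\Psi}$. It satisfies $|q(\Psi)|=|\Psi|^2$ and $\sigma(q(\Psi))\Psi=|\Psi|^2\Psi$. For a vector field $a$ we set
\[
\nabla^a=\nabla-ia,\qquad D_a=-i\sum_j\sigma(e_j)\nabla^a_{e_j}=D_0-\sigma(a),\qquad B=\curl a,
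\]
\[
E(a)=\int_M\ip{a}{X}=\int_M\ip{B}{X},\qquad \cs(a)=\int_M\ip{a}{B}.
\]
For $r\geq1$, an \emph{$r$-solution} is a smooth pair $(a,\Psi)$ satisfying the Seiberg--Witten equations
\begin{equation}
D_a\Psi=0,\qquad B=rX+w-q(\Psi)
\end{equation}
for some harmonic vector field $w$ with $\|w\|_{L^2}\leq1$.

\begin{prop}\label{existence}
For every $E_0$ there are $r_i\to\infty$ and $r_i$-solutions $(a_i,\Psi_i)$ such that $E(a_i)$ converges to a finite limit larger than $E_0$.
\end{prop}

\begin{prop}\label{limit}
There is a smooth vector field $B_*$ on $M\setminus Z$ with the following property. Let $(a_i,\Psi_i)$ be $r_i$-solutions with $r_i\to\infty$ and $E(a_i)$ bounded. Then there is a possibly empty formal sum $T=\sum m_\gamma\gamma$ of non-constant field lines, with positive integer coefficients, such that along a subsequence
\[
\int_M\ip{B_i}{V}\longrightarrow2\pi\sum m_\gamma\int_\gamma V+\int_M\ip{B_*}{V}
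\]
for all smooth $V$ with compact support in $M\setminus Z$. Every point of $M\setminus Z$ has a flow box which meets $T$ in finitely many segments.
\end{prop}

\section{Proof of Theorem \ref{main}}
We prove Lemma \ref{potential}, the a priori estimates and Proposition \ref{limit}, and then deduce the theorem. Proposition \ref{existence} is proved in Section 4.

\head{Proof of Lemma \ref{potential}} By the identity theorem the interior of $Z$ is closed, hence empty. So $Z$ is locally a proper analytic set in suitable charts. It is therefore locally connected and has finitely many components. Its $\delta$-neighbourhood has volume $O(\delta)$, and the volume bound follows from \L ojasiewicz's inequality $|X|\geq c\operatorname{dist}(\cdot,Z)^N$ \cite{Lo}.

We use the following theorem of Valette \cite[Theorem 3.1]{Va}. \emph{Let $A\ni0$ be subanalytic and $A_\epsilon=\{z\in A:|z|\leq\epsilon\}$. For small $\epsilon$ there is a Lipschitz map $H:[0,1]\times A_\epsilon\to A_\epsilon$ with $H_1=\mathrm{id}$, $H_sH_t=H_{st}$ and $|H_s(z)|=s|z|$, such that for $s>0$ the map $H_s$ is a $Cs$-Lipschitz homeomorphism onto $A_{s\epsilon}$.} Writing $z=H_{|z|/\epsilon}(z')$, we see that also $|\partial_sH_s(z)|\leq C|z|$.

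Take a chart centred at a zero in which $|X|$ is comparable to $|f|$, with $f$ analytic. Apply the theorem to
\[
A=\{(x,0)\}\cup\{(x,|f(x)|)\}\subset\R^3\times\R .
\]
The two sheets meet in $Z\times\{0\}$. By invariance of domain, these are exactly the points at which $A$ is not a topological $3$-manifold. Hence, on the open $\epsilon$-ball, $H_s$ preserves this set and its complement for $s>0$. By continuity in $s$ it then preserves each sheet. Write $H_s(x,0)=(\phi_s(x),0)$ and $H_s(x,|f(x)|)=(x',|f(x')|)$. These points have distance at most $C|f(x)|$, and $f$ is Lipschitz. It follows that
\begin{equation}\label{weight}
|f(\phi_s(x))|\leq C|f(x)|.
\end{equation}
Let $F_0(x)$ be the line integral of $X$ along $s\mapsto\phi_s(x)$. By (\ref{weight}), $F_0$ vanishes on $Z$. Apply Stokes' theorem to the Lipschitz surface swept out by a short segment under the maps $\phi_s$. Since $|\curl X|=|X|\leq C|f|$, we find that $F_0$ is Lipschitz and
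\[
|\nabla F_0-X|\leq C|x|\,|f(x)| .
\]
On a smaller ball the right hand side is at most $|X|/4$. By \L ojasiewicz's gradient inequality, the descending gradient line of $|f|^2$ from a point $x$ near $0$ converges to a point of $Z$ and has length at most $C|f(x)|^\theta$, for some $\theta>0$. Along it $|f|\leq|f(x)|$, so $|F_0(x)|\leq C|f(x)|^{1+\theta}$.

Cover $Z$ by finitely many such balls, with functions $F_l$. Choose cut-off functions $\zeta_l\geq0$ supported in them with $\sum\zeta_l=1$ near $Z$, and put $F=\sum\zeta_lF_l$. Near $Z$ we have $|\nabla F-X|\leq|X|/4+C|X|^{1+\theta}$, which proves the lemma. $\square$

\begin{lem}\label{pointwise}
Let $D_a\Psi=0$ and $B=Y-q(\Psi)$, where $\|Y\|_{C^1}\leq\rho$ and $\rho\geq1$. Then $|\Psi|^2+|B|+|\nabla^a\Psi|\leq C\rho$ and $|\nabla B|\leq C\rho^{3/2}$.
\end{lem}

\noindent\underline{Proof:} The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
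D_a^2=(\nabla^a)^*\nabla^a+\tfrac14\scal-\sigma(B).
\end{equation}
At a maximum of $|\Psi|$ it gives $|\Psi|^2\leq C\rho$, and so $|B|\leq C\rho$. Rescale a ball of radius comparable to $\rho^{-1/2}$ to unit size. The curvature is then bounded, so in a local Coulomb gauge the connection is bounded in $W^{1,6}\subset C^{0,1/2}$. Schauder estimates for the Dirac equation give $|\nabla^a\Psi|\leq C\rho^{1/2}\sup|\Psi|$. The bound on $\nabla B$ follows from the second equation. $\square$

\begin{lem}\label{apriori}
There are $C_0,\beta>0$ such that the following holds for every $r$-solution. Put $\psi=r^{-1/2}\Psi$, $b=B/r$ and $e=E(a)+C_0$. Then $e\geq2$ and
\begin{gather}
0\leq|X||B|-\ip{X}{B}\leq C-\tfrac12\Delta\big(|\psi|^2+|b|\big)\quad\text{as distributions},\label{defect}\\
\int_M\Big(|\nabla^a\psi|^2+r|b|^2+|X||B|\Big)\leq Ce,\label{energy}\\
|\cs(a)|\leq Cr^{1-\beta}e^{1+\beta}.\label{csbound}
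\end{gather}
\end{lem}

\noindent\underline{Proof:} Write $q=q(\psi)=X+w/r-b$. By Lemma \ref{pointwise}, $\psi$ and $b$ are bounded. From (\ref{weitz}) and $\re\ip{\sigma(v)\sigma(B)\psi}{\psi}=\ip{v}{B}|\psi|^2$ we get
\begin{align}
\tfrac12\Delta|\psi|^2&=\ip{B}{q}-\tfrac14\scal\,|\psi|^2-|\nabla^a\psi|^2,\label{id1}\\
\tfrac12\nabla^*\nabla q&=|\psi|^2B-\tfrac14\scal\,q-\sum_jq(\nabla^a_{e_j}\psi).\label{id2}
\end{align}
The last sum has norm at most $|\nabla^a\psi|^2$, and $\nabla^*\nabla(q+b)$ is bounded. So Kato's inequality and (\ref{id2}) yield
\[
\tfrac12\Delta|b|\leq C-|q||B|+|\nabla^a\psi|^2 .
\]
When we add (\ref{id1}), the gradient terms cancel:
\[
|q||B|-\ip{q}{B}\leq C-\tfrac12\Delta\big(|\psi|^2+|b|\big).
\]
The function $v\mapsto|v||B|-\ip{v}{B}$ is subadditive, vanishes at $v=b$, and is at most $C$ at $v=-w/r$. Since $X=q+b-w/r$, this proves (\ref{defect}). Integration gives
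\begin{equation}\label{intdefect}
\int_M\big(|X||B|-\ip{X}{B}\big)\leq C .
\end{equation}
Integrating (\ref{id1}) gives $\int(|\nabla^a\psi|^2+r|b|^2)\leq E(a)+C$. Hence $e\geq2$ and (\ref{energy}) hold if $C_0$ is large.

In particular $\|B\|_{L^2}^2\leq Cre$. Splitting $M$ at the level $|X|=\delta$ and using Lemma \ref{potential}, we find $\|B\|_{L^1}\leq Ce/\delta+C\delta^{\theta/2}(re)^{1/2}$. Since $e\leq Cr$, the choice $\delta=(e/r)^{1/4}$ gives $\|B\|_{L^1}\leq C(re)^{1/2}(e/r)^{\theta/8}$. The coexact part of $a$ is bounded in $W^{1,3/2}\subset L^3$ by $C\|B\|_{L^{3/2}}$. Therefore
\[
|\cs(a)|\leq C\|B\|_{L^{3/2}}^2\leq C\|B\|_{L^1}^{2/3}\|B\|_{L^2}^{4/3}\leq Cre\,(e/r)^{\theta/12}.\qquad\square
\]

\head{Proof of Proposition \ref{limit}} We work on compact subsets of $M\setminus Z$ and mostly drop the index $i$. In this proof constants may depend on the subset and on the bound for $E$.

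\head{Step 1} \textit{Removing the smooth part.} Let $\nu=X/|X|$ and $P=\frac12(1+\sigma(\nu))$. The image of $P$ is a Hermitian line bundle with connection $P\nabla^a$. In a local unit frame this connection is $d-iA$ with $A=a+A_0$. Here $A_0$ is independent of the solution, and $\curl A_0$ is defined on all of $M\setminus Z$. Put
\[
u=|X|^{-1/2}P\psi,\qquad j=\im\ip{P\nabla^au}{u}.
\]
We have $2|P\psi|^2=|q|+\ip{q}{\nu}$ and $2|(1-P)\psi|^2=|q|-\ip{q}{\nu}$. Hence $|1-|u|^2|+|(1-P)\psi|^2\leq C|q-X|$. Lemmas \ref{pointwise} and \ref{apriori} now show that $(1-P)\psi\to0$ in $L^2$ and
\begin{equation}\label{GL}
\int\Big(|P\nabla^au|^2+r(1-|u|^2)^2\Big)\leq C,\qquad|P\nabla^au|\leq Cr^{1/2}.
\end{equation}
Expanding $\re\ip{\sigma(v)D_a\psi}{\psi}=0$ gives $\im\ip{\nabla^a\psi}{\psi}=-\frac12\curl q$. The left hand side differs from $|X|j$ by at most $C|(1-P)\psi|(1+|\nabla^a\psi|)$, which tends to $0$ in $L^1$. Since $q\to X$ in $L^2$, we get $j\to-\nu/2$ as distributions.

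Choose a smooth function $\varrho$ on $[0,\infty)$ with $\varrho(s)=1/s$ for $s\geq1/4$, and put
\[
J=\curl\big(A+\varrho(|u|^2)j\big).
\]
By (\ref{GL}), $(\varrho(|u|^2)-1)j\to0$ in $L^1$. So, as distributions,
\[
B-J\longrightarrow B_*:=\tfrac12\curl\nu-\curl A_0 .
\]
Where $|u|>1/2$, the field $A+\varrho(|u|^2)j$ is the gradient of the phase of $u$, and $J=0$. The remaining set has volume at most $C/r$. Also $\curl j=-|u|^2\curl A+O(|P\nabla^au|^2)$, so $|J|\leq Cr$. Hence a subsequence of $J$ converges to a divergence-free vector valued Radon measure $\tau$ on $M\setminus Z$, and $B\to\tau+B_*$ as measures.

\head{Step 2} \textit{Claim:} In any coordinate box $I\times D\Subset M\setminus Z$, with coordinates $(t,y)$, the $dt$-component of $\tau$ has the form $dt\otimes\tau^t$, where for almost every $t$ the measure $\tau^t/2\pi$ is a finite integer combination of Dirac masses.

\head{Proof of claim} Let $J^t$ be the flux $2$-form of $J$ restricted to $\{t\}\times D$. For $\varphi\in C^1_c(D)$, Stokes' theorem shows that $t\mapsto\int\varphi J^t$ has $BV$-norm at most $C\|\varphi\|_{C^1}$. By Helly's theorem and a diagonal argument, a subsequence of $J^t$ converges to a distribution $\tau^t$ for every $t$. The $dt$-component of $\tau$ is then $dt\otimes\tau^t$.

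By Fatou's lemma, for almost every $t$ the integral of $r(1-|u|^2)^2$ over $\{t\}\times D$ is bounded along a further subsequence. By the gradient bound in (\ref{GL}), every disc of radius $r^{-1/2}$ centred at a point with $|u|\leq1/2$ contributes a definite amount to this integral. So the support of $J^t$ is covered by boundedly many such discs, and $J^t$ has bounded mass. Along a subsequence the discs converge to finitely many points. The integral of $J^t$ over a small fixed disc around such a point is $2\pi$ times a winding number of $u$. This proves the claim.

\head{Step 3} \textit{The limit follows the flow.} Applied to all three coordinate directions, the claim shows that $\tau$ is singular with respect to volume. Since $|\psi|^2+|b|\to|X|$ in $L^1$, lower semicontinuity and (\ref{defect}) give
\[
0\leq|X|\,|\tau+B_*|-\ip{X}{\tau+B_*}\leq C-\tfrac12\Delta|X|
\]
as measures on $M\setminus Z$. The right hand side is a smooth function there, so the singular part $|X||\tau|-\ip{X}{\tau}$ vanishes. Thus $\tau=\nu|\tau|$. In a flow box with $X=\partial_t$, the measure $\tau$ is therefore $\partial_t$ times a non-negative measure, which is independent of $t$ because $\dv\tau=0$. By the claim, $\tau/2\pi$ is in this box a finite sum of flow segments with positive integer multiplicities. These local sums define $T$. $\square$

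\head{Proof of Theorem \ref{main}} Take the solutions of Proposition \ref{existence} for a large $E_0$, and let $T=\sum m_\gamma\gamma$ be the limit from Proposition \ref{limit}. The constants below do not depend on $E_0$.

\textit{Every non-periodic line $\gamma$ of $T$ is a connection.} By the flow box property, $\gamma$ has no limit points in $M\setminus Z$. So for large $t$ it lies in $U$, and $F(\gamma(t))$ increases to $0$ with derivative at least $|X|^2/2$. Lemma \ref{potential} gives
\[
-\frac{d}{dt}|F(\gamma(t))|^{\theta/(1+\theta)}\geq C^{-1}|X(\gamma(t))| .
\]
Hence the forward half of $\gamma$ has finite length and converges to a zero. The same argument applies as $t\to-\infty$.

\textit{The total length of $T$ is large.} Fix $\zeta\in C_c^\infty(M\setminus Z)$ with $0\leq\zeta\leq1$ and $\zeta=1$ outside $U$. By $\dv B=0$, Lemma \ref{potential} and (\ref{intdefect}),
\[
E=\int\ip{X-\nabla F}{B}\leq\frac12\int|X||B|+C\int\zeta|X||B|\leq\frac12E+C+C\int\ip{\zeta X}{B}.
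\]
In the limit we obtain
\begin{equation}\label{length}
E_0\leq C+C\sum m_\gamma\operatorname{length}(\gamma).
\end{equation}

Now suppose that $X$ has no periodic field line and no closed chain. We can then number the components $Z_1,\dots,Z_N$ of $Z$ so that every connection runs from a lower to a strictly higher index. Fix a smooth function $G$ which equals $l$ near $Z_l$. Then $\nabla G$ has compact support in $M\setminus Z$, and $\int_\gamma\nabla G\geq1$ for every connection. Since $\int\ip{B}{\nabla G}=0$,
\[
2\pi\sum m_\gamma\leq2\pi\sum m_\gamma\int_\gamma\nabla G=-\int\ip{B_*}{\nabla G}\leq C .
\]
By (\ref{length}), some connection has length at least $C^{-1}E_0-C$. As $E_0$ is arbitrary, the third alternative holds. $\square$

\section{Proof of Proposition \ref{existence}}
We use the following result of Taubes \cite[Theorem 2 and Proposition 2.2]{T2}, which holds for arbitrary connections.

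\begin{thm}[Taubes]\label{taubes}
There is $p\in[3/2,2)$ with the following property. Let $\rho\geq1$, $|\curl a|\leq\rho$ and $|\nabla\curl a|\leq\rho^{3/2}$. Then $D_a$ has at most $C(\mu+\rho^{1/2})^3$ eigenvalues in $[-\mu,\mu]$, for every $\mu\geq0$. The net number of eigenvalues of $D_{sa}$, $0\leq s\leq1$, which cross zero downwards differs from $\cs(a)/8\pi^2$ by at most $C\rho^p$.
\end{thm}

The operator in \cite{T2} is $-D_a$, and the endpoints are assumed to be invertible. An arbitrarily small perturbation of the two connections arranges this. It changes the count by at most the dimensions of the kernels, which are $O(\rho^{3/2})$.

\head{Step 1} \textit{The functional and its flow.} Fix a large even integer $k$, and then $r_1$ large depending on $k$. Constants $C_k$ may depend on $k$, but neither $C$ nor $C_k$ depends on $r_1$. Put
\[
\varepsilon_0=\exp(-r_1^4),\qquad K=r_1^3/\varepsilon_0,\qquad\Theta=[0,r_1]\times[\varepsilon_0,1].
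\]
We consider pairs $x=(a,\Psi)$ with $\dv a=0$, on which $S^1$ acts by rotating $\Psi$. Write $a=a'+h$ with $a'$ coexact and $h$ harmonic. Fix a piecewise polynomial $C^3$ function $\chi_0:\R\to[0,1]$ which is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For $(r,\varepsilon)\in\Theta$ define
\[
W=\big(1+\|h\|_{L^2}^2\big)^{1/2}-1,\qquad\chi=\chi_0(W/K),\qquad Q=\big(1-(1-\varepsilon)\chi\big)W,
\]
\[
\Phi_{r,\varepsilon}(a,\Psi)=\int_M\ip{D_a\Psi}{\Psi}-\tfrac12\cs(a)+r\chi E(a)+Q .
\]
The term $Q$ confines $h$, and $\chi$ makes $\Phi$ independent of the parameters where $W\geq2K$. We have $\varepsilon_0W\leq Q\leq W$. The first two $h$-derivatives of $Q$ are bounded by $C$, and those of $\chi$ by $C/K$. Set
\[
w=\operatorname{grad}_hQ+rE(a)\operatorname{grad}_h\chi,\qquad Y=r\chi X+w .
\]
Then $d\Phi(\dot a,\dot\Psi)=\int\big(\ip{Y-q(\Psi)-\curl a}{\dot a}+2\re\ip{D_a\Psi}{\dot\Psi}\big)$.

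Let $\ell=(-\curl)\oplus D_0$, and define the $H^s$ norm by $\|x\|_s=\|(1+\ell^2)^{s/2}x\|_{L^2}$. Let $V_n$ be the span of the eigenvectors of $\ell$ with eigenvalues in $[-n,n]$, and let $\pi_n$ be the $L^2$ projection onto $V_n$. Thus $\pi_\infty$ is the projection onto divergence-free fields in the first component and the identity in the second. For $1\leq n\leq\infty$ we consider the equations
\begin{equation}\label{flow}
\dot a=\curl a+\pi_n(q(\Psi)-Y),\qquad\dot\Psi=-\eta+\pi_n(i\xi\Psi),
\end{equation}
where $\eta=\pi_nD_a\Psi$, and $\xi$ is the solution with mean zero of $\Delta\xi=-2\re\ip{\eta}{i\Psi}$. The right hand side has mean zero because $D_a$ is symmetric. Along solutions,
\begin{equation}\label{decay}
\frac{d}{dt}\Phi=-\|\dot a\|_{L^2}^2-2\|\eta\|_{L^2}^2-\|\nabla\xi\|_{L^2}^2 .
\end{equation}
For finite $n$, (\ref{flow}) is the descending gradient flow of $\Phi|_{V_n}$ for an $S^1$-invariant metric, whose dual quadratic form appears in (\ref{decay}). A \emph{trajectory} is a solution defined for all $t\in\R$.

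\head{Step 2} \textit{Claim:} There is $R=R(r_1)$ such that every trajectory for $n=\infty$ which is bounded in $H^2$ and has $\Phi\leq4K$ satisfies $\|x\|_2\leq R$ and $\|w\|_{L^2}\leq C$.

\head{Proof of claim} Let $x$ be a bounded solution of $\dot x+\ell x=f$ on $\R$, and let $x_0$ be its component in $\ker\ell$. Duhamel's formula on the positive and negative spectral subspaces gives
\begin{equation}\label{duhamel}
\sup_t\|x\|_{s+4/5}\leq C\sup_t\big(\|f\|_s+\|x_0\|_0\big).
\end{equation}
By iteration, our trajectory is smooth in space and $C^2$ in time. Since $\dv q(\Psi)=-2\re\ip{D_a\Psi}{i\Psi}$, we have $\pi_\infty q=q+\nabla\xi$. With $\nabla_t=\partial_t-i\xi$, the equations become
\[
\dot a-\nabla\xi=\curl a+q(\Psi)-Y,\qquad\nabla_t\Psi=-D_a\Psi .
\]
As $[\nabla_t,D_a]=-\sigma(\dot a-\nabla\xi)$, formula (\ref{weitz}) yields
\[
-\nabla_t^2\Psi+(\nabla^a)^*\nabla^a\Psi+\big(\tfrac14\scal+|\Psi|^2-\sigma(Y)\big)\Psi=0 .
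\]
Let $m=\sup|\Psi|^2$, which is finite. The maximum principle on $\R\times M$ gives $m\leq C(r_1+\sup\|w\|_{L^2})$. By (\ref{duhamel}), $|E|\leq C\|a'\|_{4/5}\leq C(r_1+m)$. Hence $\|w\|_{L^2}\leq C+Cr_1(r_1+m)/K$. Since $K\geq r_1^3$, these inequalities imply
\[
\|w\|_{L^2}\leq C,\qquad m+\|a'\|_{4/5}+\|\dot h\|_{L^2}\leq Cr_1,
\]
\begin{equation}\label{PhiQ}
|\Phi-Q|\leq Cr_1^2+Cr_1^{1/2}\|D_a\Psi\|_{L^2}.
\end{equation}
By (\ref{decay}), $\|D_a\Psi\|_{L^2}\to0$ along some sequence $t\to+\infty$. Since $\Phi$ decreases, it follows that $\Phi\geq-Cr_1^2$ at all times, and so $\int_\R\|D_a\Psi\|_{L^2}^2\,dt\leq5K$. By (\ref{PhiQ}), every unit interval contains a time at which $\varepsilon_0W\leq Q\leq5K$. Together with the bound on $\dot h$, this bounds $h$ in terms of $r_1$.

Now we bootstrap with (\ref{duhamel}), using that $H^s\cap L^\infty$ is an algebra, that $H^{8/5}\subset L^\infty$, and that $\|\xi\|_{H^{s+1}}\leq C\|q\|_{H^s}$. We successively bound $\Psi$ in $H^{4/5}$, then $a$ and $\xi$ in $H^{8/5}$, then $\Psi$ in $H^{8/5}$, and finally $x$ in $H^{12/5}$. This proves the claim.

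\head{Step 3} \textit{Finite dimensional approximation.} Let $\mathcal N=\{x\in V_n:\|x\|_2\leq2R,\ \Phi\leq4K\}$. Consider trajectories in $\mathcal N$ with $n\to\infty$ and parameters in $\Theta$. The nonlinear terms in (\ref{flow}) are bounded in $H^2$. So the trajectories are bounded in $H^{14/5}$ by (\ref{duhamel}), and their time derivatives are bounded in $H^1$. A subsequence therefore converges in $H^2$, locally uniformly in time, to a trajectory as in Step 2. In particular, for large $n$ all trajectories in $\mathcal N$ satisfy $\|x\|_2<2R$.

Critical points converge in this way to solutions of $D_a\Psi=0$, $B=Y-q(\Psi)$. Lemma \ref{pointwise} applies to these with $\rho=C(1+r)$, and they are $r$-solutions if $W\leq K$ and $r\geq1$. Hence for large $n$ every critical point in $\mathcal N$ satisfies
\begin{equation}\label{crit}
\Phi=r\chi E-\tfrac12\cs+Q,\qquad|E|\leq C(1+r),\qquad|\cs|\leq C(1+r)^2,
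\end{equation}
and, with $e=E+C_0$,
\begin{equation}\label{crit2}
e\geq1,\qquad|\cs|\leq Cr^{1-\beta}e^{1+\beta}\qquad\text{if }W\leq K\text{ and }r\geq1 .
\end{equation}
Let $n_0$ be the real dimension of the negative space of $\ell$ in $V_n$. We claim that, for large $n$, the Morse index and nullity of these critical points satisfy
\begin{equation}\label{index}
\Big|\ind-n_0-\frac{\cs}{4\pi^2}\Big|+\nul\leq C(1+r)^p .
\end{equation}
It suffices to check this along a sequence converging to some $(a,\Psi)$. With respect to the norm $\|\dot a\|_{L^2}^2+2\|\dot\Psi\|_{L^2}^2$, the Hessian differs from $\ell_n=(-\curl)\oplus\pi_nD_a\pi_n$ on $V_n$ by an operator of norm at most $\mu=C(1+r)^{1/2}$. So $\ind$ and $\ind+\nul$ differ from the index of $\ell_n$ by at most the number of eigenvalues of $\ell_n$ in $[-\mu,\mu]$.

Since $D_0$ has compact resolvent, $D_0-s\pi_n\sigma(a)\pi_n$ converges to $D_{sa}$ in the norm resolvent sense, uniformly in $s\in[0,1]$. By Theorem \ref{taubes} and Weyl's bound for $\curl$, the number of eigenvalues just mentioned is therefore at most $C(1+r)^{3/2}$ for large $n$. For the same reason, the index of $\ell_n$ is $n_0$ plus twice the downward spectral flow of $D_{sa}$, up to the real dimensions of the kernels at the endpoints. Theorem \ref{taubes} now gives (\ref{index}).

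\head{Step 4} \textit{The min-max value.} Fix a large $n$ and a regular value $\Lambda\in(3K,4K)$ of $\Phi_{0,1}|_{V_n}$. By (\ref{crit}), a critical point of $\Phi_{r,\varepsilon}$ in $\mathcal N$ at level $\Lambda$ would have $W>2K$. It would then be a critical point of $\Phi_{0,1}$ at the same level, so none exists. It follows that the union $S_{r,\varepsilon}$ of all trajectories in $\mathcal N\cap\{\Phi\leq\Lambda\}$ is a compact isolated invariant set, and that these sets are related by continuation over $\Theta$.

For an $S^1$-invariant isolated invariant set $S$, let $\mathbf H^*(S)$ be the reduced rational Borel cohomology of its equivariant Conley index \cite{Co,Fl,Ma}. We need two facts.
\begin{itemize}
\item[(A)] If $\mathbf H^d(S)\neq0$, then $S$ contains a critical point with $\ind\leq d$ which has $\Psi=0$ or satisfies $\ind+\nul\geq d$.
\item[(B)] Suppose that $S$ contains exactly one critical point with $\Psi=0$, and that it is non-degenerate of index $d_0$ within $\{\Psi=0\}$. If $d\equiv d_0$ modulo $2$ and all critical points in $S$ have $\ind+\nul<d-1$, then $\mathbf H^d(S)\neq0$.
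\end{itemize}
To see this, make all critical orbits non-degenerate by a $C^2$-small invariant perturbation \cite{Wa}. Each new orbit lies near an old critical point, and its index lies between $\ind$ and $\ind+\nul$ of that point. In the Morse relations, a free orbit of index $i$ contributes one generator, in degree $i$. A fixed point of index $i$ contributes one in each degree $i,i+2,\dots$. This gives (A). In case (B) there is still exactly one fixed critical point, and its index has the parity of $d_0$. So there is one generator in degree $d$ and none in degrees $d\pm1$.

Put $d=n_0+k$. At $(r,\varepsilon)=(0,1)$ the restriction of $\Phi$ to $\{\Psi=0\}$ is $W-\frac12\cs$. Its only critical point is the origin, which is non-degenerate with index of the same parity as $n_0$. By (\ref{crit}), (\ref{index}) and (B), there is a non-zero class $\kappa\in\mathbf H^d(S_{0,1})$ if $k$ is large. Continue $\kappa$ over the convex set $\Theta$. For a regular value $t$, let $S^t$ be the attractor formed by the trajectories of $S_{r,\varepsilon}$ in $\{\Phi<t\}$. Define
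\[
c(r,\varepsilon)=\inf\{t:\ \kappa\text{ has non-zero image in }\mathbf H^d(S^t)\}.
\]
The function $\Phi$ is semialgebraic on $\Theta\times V_n$, so each $\Phi_{r,\varepsilon}$ has finitely many critical values. The exact sequence of an attractor-repeller pair shows that the set of critical points of $S_{r,\varepsilon}$ at level $c$ has non-zero $\mathbf H^d$. We call its elements \emph{min-max points}; fact (A) applies to this set. A regular value stays regular for nearby parameters, and the map to $\mathbf H^d(S^t)$ commutes with continuation. Hence $c$ is continuous.

Outside a nowhere dense semialgebraic subset of $\Theta$, the critical values in $\mathcal N$ form finitely many disjoint $C^1$ graphs. After enlarging this subset, every critical point in $\mathcal N$ also lies on a local $C^1$ family of critical points parametrised by $(r,\varepsilon)$. Indeed, stratify the set of pairs (parameter, critical point) so that the projection to $\Theta$ has constant rank on each stratum, and discard the images of the strata of rank less than two \cite{BCR}. Being continuous, $c$ follows one graph over each component of the remaining set. So $c$ is semialgebraic, and for these parameters we have at \emph{every} min-max point
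\begin{equation}\label{derivative}
\partial_rc=\partial_r\Phi=\chi E,\qquad\partial_\varepsilon c=\partial_\varepsilon\Phi=\chi W\geq0 .
\end{equation}

Let $r_0=c_0\sqrt k$, where $c_0>0$ is a small constant and $k$ is so large that $r_0\geq1$. For $r\leq r_0$, (\ref{crit}) and (\ref{index}) give $\ind+\nul<d$. By (A), some min-max point then has $\Psi=0$. In particular $c(0,1)=0$. Now (\ref{derivative}) and (\ref{crit}) give $|c|\leq C(1+r)^2$ on $\Theta$. At min-max points we therefore have $\varepsilon_0W\leq Q\leq Cr_1^2$, and so
\[
W<K,\qquad\chi=1,\qquad Q=\varepsilon W .
\]
The only critical point with $\Psi=0$ and $W<K$ is $a=rX$. Hence
\begin{equation}\label{start}
c(r_0,\varepsilon)=\tfrac12r_0^2\|X\|_{L^2}^2 .
\end{equation}
Moreover $Q=\varepsilon\,\partial_\varepsilon c$ at min-max points, so
\[
\int_{\varepsilon_0}^1\Big(\int_0^{r_1}Q\,dr\Big)\frac{d\varepsilon}{\varepsilon}\leq Cr_1^3,\qquad\text{whereas}\qquad\int_{\varepsilon_0}^1\frac{d\varepsilon}{\varepsilon}=r_1^4 .
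\]
We can thus fix $\varepsilon$ such that $\int_0^{r_1}Q\,dr\leq1$ and (\ref{derivative}) holds for all but finitely many $r$.

\head{Step 5} \textit{Bounds for $E$.} By (\ref{derivative}) and (\ref{crit}), the values of $e$, $Q$ and $\cs$ at min-max points depend only on $r$, with finitely many exceptions. The function $y(r)=c(r,\varepsilon)/r+C_0$ is continuous and piecewise $C^1$ on $[1,r_1]$. It satisfies $y(1)\leq C$ and
\begin{equation}\label{ode}
ry'=e-y=\frac{\frac12\cs-Q}{r}.
\end{equation}

\textit{Upper bound.} By (A), some min-max point has $\ind\leq n_0+k$. So (\ref{index}) gives $\cs\leq C_kr^p$. As $Q\geq0$, (\ref{ode}) yields first $y\leq C_kr^{p-1}$ and then $e\leq C_kr^{p-1}$. Inserting this into (\ref{crit2}), we get
\[
|\cs|\leq C_kr^{1-\delta}e,\qquad\delta=(2-p)\beta>0 .
\]
Once $r$ exceeds a constant depending only on $k$, (\ref{ode}) now gives $e\leq2y$ and $y'\leq C_kr^{-1-\delta}y$. Hence $y\leq C_k$ and $e\leq C_k$ on $[1,r_1]$.

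\textit{Lower bound.} Where $e\geq y$ we have $y'\geq0$. Where $e<y$, (\ref{crit2}) and (\ref{ode}) give $y'\geq-Cy^{1+\beta}r^{-1-\beta}-Q$. Let $y_0=c_1r_0$ with a small constant $c_1>0$. By (\ref{start}), $y(r_0)\geq y_0$. On any subinterval of $[r_0,r_1]$ on which $y\leq y_0$, the function $y$ decreases by at most
\[
Cy_0^{1+\beta}r_0^{-\beta}+1=Cc_1^\beta y_0+1\leq y_0/2,
\]
provided $c_1$ is small and $k$ is large. Therefore $y\geq y_0/2$ on $[r_0,r_1]$.

Finally choose a non-exceptional $r\in[r_1-1,r_1]$ with $Q\leq2$. If $r_1$ is large, (\ref{ode}) gives $|e-y|\leq1$ there. So there is a critical point in $\mathcal N$ with $W<K$ and
\[
\tfrac12c_0c_1\sqrt k-C_0-1\leq E\leq C_k .
\]
Letting $n\to\infty$ as in Step 3, we obtain an $r$-solution with $r\in[r_1-1,r_1]$ and the same bounds. Choose $k$ so that the lower bound exceeds $E_0$, let $r_1\to\infty$, and pass to a subsequence. $\square$

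\section{Proof of Theorem \ref{example}}
We first reduce the construction of the metric to a local condition. For smooth forms with non-degenerate zeros, the existence of a smooth metric is characterised in \cite{CK}.

\begin{lem}\label{metric}
Let $\alpha$ be an analytic $1$-form on a compact analytic $3$-manifold $M$; if $\partial M\neq\emptyset$, assume that the data extend across the boundary. Define $V$ by $\iota_V\Omega=d\alpha$ for a positive analytic volume form $\Omega$. Suppose that near every point there is an analytic metric $h$ with $h(V,\cdot)=\alpha$. Then there is an analytic metric $g$ with $\star_gd\alpha=\alpha$, and the $g$-dual of $\alpha$ is a positive multiple of $V$.
\end{lem}

The hypothesis does not depend on $\Omega$. It is automatic where $\alpha\wedge d\alpha>0$, since there $\alpha(V)>0$.

\medskip\noindent\underline{Proof:} The map $h\mapsto h(V,\cdot)$ on symmetric tensors is a morphism of coherent analytic sheaves, and $\alpha$ is a section of its image. We apply Cartan's theorems for real analytic manifolds \cite{Ca,Gr}. By Theorem B, $\alpha$ has a global analytic preimage $h_0$. By Theorem A and compactness, the kernel is generated along $M$ by finitely many global sections $h_1,\dots,h_N$. By hypothesis there are local functions $f_l$ for which $h=h_0+\sum f_lh_l$ is positive definite. This condition is convex and open. So a partition of unity gives global smooth $f_l$, and approximation gives global analytic ones. Write $\Omega=f\vol_h$. Then $d\alpha=f\star_h\alpha$, and $g=f^2h$ has the required properties. $\square$

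\head{Step 1} \textit{A surgery link.} Let $\hat M$ be the closed manifold obtained by capping off $\partial M$ with balls. Let $\alpha$ be the standard contact form on an irrational ellipsoid $S^3\subset\mathbb C^2$. Its Reeb flow has exactly two periodic orbits.

We claim that $\hat M$ is obtained from $S^3$ by surgery on an analytic Legendrian link which meets both orbits, where each component is framed by its Thurston--Bennequin number $tb$. We use standard facts from \cite{GS}. The manifold $\hat M$ is given by integral surgery on some link, with coefficients $m_l$. Realise this link by Legendrian knots $L_l$, and stabilise until $tb(L_l)\leq m_l$. Add $m_l-tb(L_l)$ small Legendrian meridians with $tb=-1$ to $L_l$. Blowing down such a meridian raises the framing of $L_l$ by one. So surgery with the framings $tb$ on the enlarged link gives $\hat M$.

The link lies in the complement of a point, which is analytically contactomorphic to standard $\R^3$. We make the link analytic by approximating the Lagrangian projection of each component by a trigonometric polynomial curve of signed area zero. Finally we add two small analytic Legendrian unknots with $tb=-1$, split from the rest, one through each periodic orbit. They do not change the result of the surgery.

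\head{Step 2} \textit{Surgery without new periodic orbits.} Near a component $L$ there are analytic coordinates with
\[
\alpha=dt+u\,d\theta,\qquad L=\{t=u=0\},\qquad\theta\in\R/2\pi\mathbb Z .
\]
Indeed, take an analytic annulus through $L$ transverse to the Reeb field, with coordinates in which $d\alpha=du\wedge d\theta$ and $L=\{u=0\}$. On it, $\alpha-u\,d\theta=dv$ for a function $v$ vanishing on $L$. Let $t$ be $v$ plus the Reeb time from the annulus. The circles on which $t$ and $u$ are constant represent the framing $tb$.

For small $\delta>0$, remove the annulus $\{u=0,\ |t|\leq\delta\}$. On a solid torus with coordinates $(x,y,\varphi)$ and $s=x^2+y^2<1$, put
\[
t=-\delta(1+s)\cos\varphi,\qquad u=\delta s\sin\varphi,\qquad\theta=\arg(x+iy).
\]
The curves $s=\mathrm{const}$ are nested ellipses around the removed slit in the $(t,u)$-plane. So these formulas identify $\{0<s<1\}$ analytically with a neighbourhood of the annulus, minus the annulus. Glue in the solid torus by this map. Its meridian is a circle on which $t$ and $u$ are constant, so this is the surgery of Step 1.

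With $\vartheta=x\,dy-y\,dx$, the form $\alpha$ becomes
\[
\alpha=\delta\big(-d((1+s)\cos\varphi)+\sin\varphi\,\vartheta\big).
\]
It thus extends analytically over the core circle. For $\Omega=\delta\,dx\wedge dy\wedge d\varphi$ we compute
\[
V=-\cos\varphi\,(x\partial_x+y\partial_y)+2\sin\varphi\,\partial_\varphi .
\]
Since $\vartheta(V)=0$, we have $h(V,\cdot)=\alpha$ for
\[
h=\delta\Big(2\,dx^2+2\,dy^2+\tfrac12(1+s)\,d\varphi^2+\tfrac12(\vartheta\otimes d\varphi+d\varphi\otimes\vartheta)\Big).
\]
This tensor is positive definite because $\frac12(1+s)>\frac18s$. In particular $\alpha\wedge d\alpha=h(V,V)\Omega$, so $\Omega$ has the correct orientation. The field $V$ has two zeros, at $s=0$ and $\varphi\in\{0,\pi\}$, and both are non-degenerate. The core consists of these zeros and two connections.

Doing this for every component gives an analytic form on $\hat M$. The cores are invariant and are not periodic orbits. Any periodic orbit of $V$ would therefore be a periodic Reeb orbit of the ellipsoid which avoids the removed annuli. By Step 1 there is none.

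\head{Step 3} \textit{Boundary spheres.} Near a point where $\alpha\neq0$, choose analytic Darboux coordinates with $\alpha=dx_3+x_1\,dx_2-x_2\,dx_1$. Remove the segment $\{x_1=x_2=0,\ |x_3|\leq\delta\}$. For $(x,y,z)\in S^2$ and $0<s<1$ put
\[
(x_1,x_2,x_3)=\big(\sqrt{\delta s}\,x,\ \sqrt{\delta s}\,y,\ \delta(1+s^2)z\big).
\]
The surfaces $s=\mathrm{const}$ are nested ellipsoids around the segment. Adding the sphere $s=0$ therefore produces the manifold with one open ball removed. The form becomes
\[
\alpha=\delta\big(d((1+s^2)z)+s\,\vartheta\big),
\]
which extends analytically across $s=0$. For $\Omega=\delta\,dz\wedge ds\wedge d\arg(x+iy)$ we find
\[
V=\operatorname{grad}_{S^2}z+2sz\,\partial_s,\qquad\alpha(V)=\delta\big((1+s^2)(1-z^2)+4s^2z^2\big).
\]
So $V$ is tangent to the new boundary, and $\alpha\wedge d\alpha>0$ except at its two poles, which are non-degenerate zeros. Near the poles,
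\[
h=\delta\Big((1+s^2)g_{S^2}+ds^2+\frac{1}{2z}(\vartheta\otimes ds+ds\otimes\vartheta)\Big)
\]
is a metric with $h(V,\cdot)=\alpha$. The boundary flow is a gradient flow, and every interior field line is part of an old field line. Hence no periodic orbit has been created.

Repeating this once for each component of $\partial M$ gives a manifold diffeomorphic to $M$. Lemma \ref{metric} now provides the metric and the field $X$. $\square$

\begin{thebibliography}{99}
\footnotesize
\bibitem{AK} V.~I.~Arnold and B.~A.~Khesin. \emph{Topological Methods in Hydrodynamics}. Springer, 1998.
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{CK} R.~Cardona and W.~Kepplinger. Contact topology and intrinsic characterization of transversely vanishing curl eigenforms. arXiv:2610.36212, 2026.
\bibitem{Ca} H.~Cartan. Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes. \emph{Bull. Soc. Math. France} 85, 1957.
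\bibitem{Co} C.~Conley. \emph{Isolated Invariant Sets and the Morse Index}. Amer. Math. Soc., 1978.
\bibitem{Do} T.~Dombre, U.~Frisch, J.~M.~Greene, M.~H\'enon, A.~Mehr and A.~M.~Soward. Chaotic streamlines in the ABC flows. \emph{J. Fluid Mech.} 167, 1986.
\bibitem{EP1} A.~Enciso and D.~Peralta-Salas. Knots and links in steady solutions of the Euler equation. \emph{Ann. of Math.} 175, 2012.
\bibitem{EP2} A.~Enciso and D.~Peralta-Salas. Nondegeneracy of the eigenvalues of the Hodge Laplacian for generic metrics on $3$-manifolds. \emph{Trans. Amer. Math. Soc.} 364, 2012.
\bibitem{EG} J.~Etnyre and R.~Ghrist. Contact topology and hydrodynamics I: Beltrami fields and the Seifert conjecture. \emph{Nonlinearity} 13, 2000.
\bibitem{Fl} A.~Floer. A refinement of the Conley index and an application to the stability of hyperbolic invariant sets. \emph{Ergodic Theory Dynam. Systems} 7, 1987.
\bibitem{Ge} W.~Gerner. Typical field lines of Beltrami flows and boundary field line behaviour of Beltrami flows on simply connected, compact, smooth manifolds with boundary. arXiv:2005.06590, 2020.
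\bibitem{GS} R.~E.~Gompf and A.~I.~Stipsicz. \emph{$4$-Manifolds and Kirby Calculus}. Amer. Math. Soc., 1999.
\bibitem{Gr} H.~Grauert. On Levi's problem and the imbedding of real-analytic manifolds. \emph{Ann. of Math.} 68, 1958.
\bibitem{Ho} H.~Hofer. Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three. \emph{Invent. Math.} 114, 1993.
\bibitem{HL} M.~Hutchings and Y.-J.~Lee. Circle-valued Morse theory and Reidemeister torsion. \emph{Geom. Topol.} 3, 1999.
\bibitem{HT} M.~Hutchings and C.~H.~Taubes. The Weinstein conjecture for stable Hamiltonian structures. \emph{Geom. Topol.} 13, 2009.
\bibitem{KLS} T.~Khandhawit, J.~Lin and H.~Sasahira. Unfolded Seiberg--Witten Floer spectra, I: Definition and invariance. \emph{Geom. Topol.} 22, 2018.
\bibitem{Le} Y.-J.~Lee. From Seiberg--Witten to Gromov: MCE and singular symplectic forms. arXiv:2106.14411, 2021.
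\bibitem{Lo} S.~\L ojasiewicz. \emph{Ensembles semi-analytiques}. IHES, 1965.
\bibitem{Ma} C.~Manolescu. Seiberg--Witten--Floer stable homotopy type of three-manifolds with $b_1=0$. \emph{Geom. Topol.} 7, 2003.
\bibitem{Re} A.~Rechtman. Existence of periodic orbits for geodesible vector fields on closed $3$-manifolds. \emph{Ergodic Theory Dynam. Systems} 30, 2010.
\bibitem{St} M.~Struwe. The existence of surfaces of constant mean curvature with free boundaries. \emph{Acta Math.} 160, 1988.
\bibitem{T4} C.~H.~Taubes. Seiberg--Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic $2$-forms. \emph{Geom. Topol.} 3, 1999.
\bibitem{T1} C.~H.~Taubes. The Seiberg--Witten equations and the Weinstein conjecture. \emph{Geom. Topol.} 11, 2007.
\bibitem{T2} C.~H.~Taubes. Asymptotic spectral flow for Dirac operators. \emph{Comm. Anal. Geom.} 15, 2007. Numbering as in arXiv:math/0612126.
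\bibitem{T3} C.~H.~Taubes. An observation concerning uniquely ergodic vector fields on $3$-manifolds. arXiv:0811.3983, 2008.
\bibitem{Va} G.~Valette. Poincar\'e duality for $L^p$ cohomology on subanalytic singular spaces. \emph{Math. Ann.} 380, 2021. The theorem is restated in Section 2 of arXiv:2111.12338.
\bibitem{Wa} A.~G.~Wasserman. Equivariant differential topology. \emph{Topology} 8, 1969.
\end{thebibliography}
\end{document}
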